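\documentclass[11pt,reqno]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\sT}{\mathsf T}
\newcommand{\s}{\mathsf s}
\newcommand{\T}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Affine opers for the ground states of quantum KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feigin and Frenkel conjectured that the spectrum of the quantum KdV system of an affine Kac-Moody algebra $\g$ is encoded by opers for the Langlands dual algebra. We prove this for the ground states, for every untwisted $\g$. Namely, the vacuum eigenvalue of each transfer matrix, which is a series of integrals of screening currents, equals a $q$-character evaluated on the spectral determinants of an explicit affine oper.

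In types $B$, $C$, $F$ and $G$ this oper differs from the one that has been assigned to the ground state in the literature. We show that the latter does not give the quantum KdV eigenvalues.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}
In this paper we determine the ground state eigenvalues of the quantum KdV system attached to an arbitrary simple Lie algebra $\dot\g$. We write $\g$ for the untwisted affinization of $\dot\g$ and ${}^L\g$ for the Langlands dual of $\g$.

\subsection{}
The screening operators of the simple roots of $\g$ define affine Toda field theory and the $\g$-KdV hierarchy. Their classical relation to affine opers is understood: Young \cite{Y} showed that the integrals of motion of conformal affine Toda theory yield the cohomology classes which parameterize affine opers on $\mathbb P^1$. The question behind that work is a quantum one. Feigin and Frenkel \cite{FF} conjectured that ${}^L\g$-opers encode the \emph{eigenvalues} of the quantum Hamiltonians. For quantum KdV this is known as the ODE/IM correspondence.

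For $\dot\g=\mathfrak{sl}_2$ the ground state correspondence was discovered by Dorey and Tateo \cite{DT} and established by Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ2}; for $\mathfrak{sl}_3$ see \cite{BHK}. For general $\dot\g$ the main evidence is that both sides produce solutions of one system of functional equations, the $Q\tilde Q$-system \cite{MRV1,MRV2,FH,MR}. That system has a great many solutions, however, so it does not decide which oper belongs to which state. For recent work on the local Hamiltonians see \cite{IIK,MRu}.

\subsection{}
Let us describe the two sides. Let $r\in\{1,2,3\}$ be the lacing number of $\dot\g$, let $h$ and $h^\vee$ be its Coxeter and dual Coxeter numbers, and put $H:=rh^\vee$. Normalize the invariant form so that $(\al_i|\al_i)=2d_i$ with $d_i\in\{1,r\}$ for the simple roots $\al_i$, $i\in I$, of $\g$. The system depends on a coupling $\eps$, and we set $q:=e^{\pi\ii\eps}$ and $q_i:=q^{d_i}$. Its Fock modules are labelled by a momentum $P\in\dot\h^*$. For a word $w=(i_1,\dots,i_n)$ in $I$, of weight $|w|=\sum_a\al_{i_a}$, put
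\[
J_w(P):=\int_{2\pi>\theta_1>\dots>\theta_n>0}\ \prod_a e^{\ii\theta_a(\al_{i_a}|P)}\prod_{a<b}\Big(2\sin\frac{\theta_a-\theta_b}2\Big)^{\eps(\al_{i_a}|\al_{i_b})}d\theta .
\]
The integrand is the vacuum matrix element of a product of screening currents on the circle. The integral converges for $0\le\eps<1/(2r)$, because a cluster of $k\ge2$ colliding points has total exponent at least $-\eps rk>1-k$.

Each finite-dimensional $U_q(\g)$-module $V$ (of type 1) defines a transfer matrix, the twisted trace over $V$ of the path-ordered exponential of the screening currents \cite{BLZ1,BHK,FH}. Its coefficients are the non-local quantum KdV Hamiltonians. Its eigenvalue on the highest weight vector of the Fock module is
\begin{equation}\label{TV}
T_V(\la;P)=\sum_{m\ge0}\la^mT_{V,m}(P),\qquad T_{V,m}(P):=\sum_{|w|=m\delta}\Tr_V(Ke_w)\,J_w(P).
\end{equation}
Here $\delta$ is the minimal positive imaginary root, $e_w=e_{i_1}\cdots e_{i_n}$ is a product of Chevalley generators, and $K$ acts on vectors of weight $\mu$ by $K^\mu:=e^{-2\pi\ii(\mu|P)}$. We take \eqref{TV} as our definition.

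On the other side, ${}^L\g$ is the twisted affinization of a simply laced Lie algebra $\tilde\g$ by a diagram automorphism $\sigma$ of order $r$. The fixed subalgebra $\tilde\g^\sigma$ is ${}^L\dot\g$, with Cartan subalgebra $\dot\h^*$. Let $f$ be the sum of the negative Chevalley generators of $\tilde\g$. Let $X$ be a highest root vector of $\tilde\g^\sigma$, and $v$ a highest weight vector of the $e^{2\pi\ii/r}$-eigenspace of $\sigma$. Consider
\begin{equation}\label{oper}
\nabla=\del_t+f+P+e^{t/r}v+\la e^{\eps t}X .
\end{equation}
Since $f+v$ is the image of the cyclic element $p_{-1}$ of ${}^L\g$, this is an ${}^L\g$-oper written in an evaluation representation. Pairing its subdominant solutions at $t=-\infty$ and at $t=+\infty$ gives one \emph{spectral determinant} $Q_j(\la;P)=1+O(\la)$ for each fundamental weight $\omega_j$ of $\dot\g$. It is entire in $\la$. (Details are in Section~\ref{sec:ode}.)

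\begin{thm}\label{main}
For all $\eps\in(0,1/(2r))$ outside a countable set there is a constant $c\ne0$ with the following property. For every finite-dimensional $U_q(\g)$-module $V$ and every $P$ with dominant real part, $T_V(\la;P)$ is obtained from the $q$-character of $V$ by the substitution
\begin{equation}\label{baxter}
Y_{j,a}\longmapsto K^{\omega_j}\,\frac{Q_j(ca\la q_j^{-1};P)}{Q_j(ca\la q_j;P)} .
\end{equation}
\end{thm}

For generic $P$ these relations determine the series $Q_j$ (Lemma~\ref{jac}). So the theorem says that the Baxter functions of the ground state are the spectral determinants of \eqref{oper}.

\subsection{}
If $r=1$ then $v$ and $X$ are proportional, and \eqref{oper} is the expected oper. If $r>1$ it is not. The oper assigned to the ground state in \cite{FH,MR} is that of \cite{MRV2}, with potential $x^{Mh^\vee}-E$, $M>0$. In a logarithmic coordinate it reads
\begin{equation}\label{old}
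\nabla'=\del_t+f+P+\big(e^{t/r}+\la e^{\eps't}\big)v,\qquad \eps'=\frac1{r(M+1)} .
\end{equation}
Its spectral determinants $Q'_j$ do solve a $Q\tilde Q$-system. Matching the twists in that system identifies the parameter $P$ in \eqref{old} with the momentum, up to a sign which accounts for the freedom $q\leftrightarrow q^{-1}$.

\begin{thm}\label{false}
Suppose $r>1$. Let $\al_i$ be a short simple root of $\dot\g$ and let $\eps>0$ be sufficiently small. There is no choice of $M>0$, of $C\in\CC$ and of sign for which $Q_i(\la;P)=Q_i'(C\la;\pm P)$ identically in $P$. Equality already fails at first order in $\la$.
\end{thm}

Thus the conjecture is false in every non-simply laced type when it is formulated with \eqref{old}. The form of \eqref{oper} can be guessed by counting dimensions. The integrals in $T_{V,1}$ scale like $P^{1-h+\eps H}$, which involves both Coxeter numbers, and the heights of $X$ and $v$ are $h-1$ and $h^\vee-1$.

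\subsection{}
The strategy goes back to \cite{BLZ2}, where the $\mathfrak{sl}_2$ ground state is singled out by its analyticity in a half-plane of momenta. In higher rank we show that the first discrepancy between the two sides gives entire Weyl-invariant functions of $P$ with too many zeros for their growth. On the KdV side the zeros come from Beck's PBW basis. On the oper side the growth estimate needs a spectral gap, which we obtain by potential theory, in the spirit of the theory of Nikishin systems \cite{NS}. The derivation of the $Q\tilde Q$-system from relations among subdominant solutions follows \cite{DDMST,MRV1,MRV2}, and Lemma~\ref{nonzero} adapts an observation of Lusztig on Coxeter varieties \cite{Lu1}.

We do not treat excited states or twisted $\g$, and we do not evaluate $c$.

\subsection{}
The plan is as follows. Section~\ref{sec:cartan} fixes conventions. Section~\ref{sec:im} deals with the integrals \eqref{TV}. The spectral gap is proved in Section~\ref{sec:gap} and used in Section~\ref{sec:ode} to study the spectral determinants. Theorems~\ref{main} and~\ref{false} are proved in Section~\ref{sec:proofs}.

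\section{Cartan data}\label{sec:cartan}
Unless stated otherwise we work to a fixed but arbitrary order in $\la$. We take $\eps>0$ sufficiently small in terms of that order, and such that $q$ is transcendental.

\subsection{Folding}\label{sec:fold}
Let $\ell$, $\Delta$ and $W$ be the rank, root system and Weyl group of $\dot\g$, and let $w_0\in W$ be the longest element. Outside words, $i$ and $j$ denote nodes of $\dot\g$. Put $d_\al=(\al|\al)/2$, $P_i=(\al_i|P)$ and $a_{ij}=(\al_i|\al_j)/d_i$. For $j\ne i$ let
\[ N_{ij}:=\{a_{ij}+1,\ a_{ij}+3,\ \dots,\ -a_{ij}-1\}, \]
a set with $-a_{ij}$ elements.

For $\dot\g=B_\ell,C_\ell,F_4,G_2$ we have $\tilde\g=A_{2\ell-1},D_{\ell+1},E_6,D_4$ respectively, and otherwise $\tilde\g=\dot\g$. We write $\bi,\bj$ for nodes of $\tilde\g$ and $i,j$ for their $\sigma$-orbits, which are the nodes of $\dot\g$. The orbit $j$ has $d_j$ elements, of which $-a_{ij}$ are adjacent to $\bi$ when $i\neq j$. Let $\tilde\h$, $\tilde W$, $\beta_\bj$, $\varpi_\bj$ and $L_\bj$ be the Cartan subalgebra, Weyl group, simple roots, fundamental weights and fundamental modules of $\tilde\g$. We identify $\dot\h^*$ with $\tilde\h^\sigma$ by $\beta_\bj(P)=P_j/d_j$.

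Complete $f$ to a $\sigma$-fixed $\mathfrak{sl}_2$-triple $(e,2\check\rho,f)$. The Kostant slice $f+\tilde\g^e$ consists of regular elements and maps isomorphically onto $\tilde\h/\tilde W$. The coordinate along a vector of height $\nu$ is an invariant of degree $\nu+1$ \cite{Ko2}. The $\sigma$-fixed part of $\tilde\g^e$ has a basis $X_1=e,\dots,X_\ell=X$ whose heights $\nu_a$ are the exponents of $\dot\g$. Thus $\sum_a\nu_a=|\Delta_+|$, and $\nu_a<\nu_\ell=h-1$ for $a<\ell$. In the other eigenspaces of $\sigma$ on $\tilde\g^e$ the heights are at most $h^\vee-1$. In the $e^{2\pi\ii/r}$-eigenspace this value is attained only on $\CC v$. We write
\[ \s(P)=f+\sum_aI_a(P)X_a=n(P)(f+P)n(P)^{-1}, \]
where the $I_a$ are $W$-invariant and $n(P)$, which is polynomial in $P$, lies in the positive unipotent group of $\tilde\g^\sigma$. This group fixes $v$ and $X$.

\subsection{Walls}\label{sec:walls}
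Choose for each $\bj$ a residue class $\kappa_\bj\subset\ZZ$ modulo $2d_j$, so that
\[ \kappa_{\sigma\bj}=\kappa_\bj+2,\qquad \kappa_\bi+d_i\subset\kappa_\bj\quad\text{if }\bi\sim\bj\text{ and }d_j\le d_i . \]
To do so, choose the class at one node with $d_j=r$ and propagate along the diagram. We call the elements of $\kappa_\bj+d_j$ the \emph{walls} of $\bj$. Two properties follow at once.
\begin{enumerate}
\item[(W1)] If $k$ is a wall of $\bi$, each neighbour $\bj$ has a unique $k_\bj\in\kappa_\bj$ with $|k_\bj-k|<d_j$. As $\bj$ runs over the neighbours in the orbit $j$, the difference $k_\bj-k$ runs over $N_{ij}$. In particular, adjacent nodes share no wall.
\item[(W2)] Given two consecutive integers and an orbit $j$, exactly one of the integers is a wall of a node of the orbit, and that node is unique.
\end{enumerate}
There are positive numbers $c_j$ with
\begin{equation}\label{mass}
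2c_i\cos\frac{\pi d_i}H=\sum_{j\ne i}c_j\sum_{n\in N_{ij}}\cos\frac{\pi n}H .
\end{equation}
For $r=1$ take the Perron-Frobenius vector. For $B_\ell$ take $c_j=\sin(2\pi j/H)$. For $C_\ell$ take $c_j=\sin(\pi j/H)$ for $j<\ell$ and $c_\ell=1/2$. For $F_4$ and $G_2$, listing long roots first, take $(\sin\frac\pi9,\sin\frac{2\pi}9,\sin\frac\pi3,\sin\frac\pi3/(2\cos\frac\pi{18}))$ and $(1,\sqrt2)$.

\subsection{$q$-characters}\label{sec:qchar}
We recall some facts from \cite{FR,FM}. The Grothendieck ring of finite-dimensional $U_q(\g)$-modules is commutative. It is generated by the fundamental modules $V_1,\dots,V_\ell$ and their shifts under $e_0\mapsto ae_0$. The $q$-character $\chi_q$ is a ring homomorphism to $\ZZ[Y_{j,a}^{\pm1}]$. A monomial $\prod Y_{j,a}^{u_{j,a}}$ records a generalized eigenvector on which the suitably normalized Drinfeld generators $h_{j,n}$, $n\ge1$, have eigenvalues $\sum_au_{j,a}a^n$. The $\chi_q(V_k)$ are Laurent polynomials, independent of $q$, in the variables $Y_{j,q^n}$. For each $i$, every $q$-character is a polynomial in the $Y_{j,a}^{\pm1}$ with $j\neq i$ and the expressions
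\begin{equation}\label{block}
Y_{i,a}\big(1+A_{i,aq_i}^{-1}\big),\qquad A_{i,a}:=Y_{i,aq_i}Y_{i,aq_i^{-1}}\prod_{j\ne i}\prod_{n\in N_{ji}}Y_{j,aq^n}^{-1}.
\end{equation}

Let $\sum_m\la^m\sT_{V,m}(y)$ be the image of $\chi_q(V)$ under $Y_{j,a}\mapsto K^{\omega_j}\exp\sum_{n\ge1}y_{j,n}a^n\la^n$. Form the column vectors $\sT_m=(\sT_{V_k,m})_k$, $T_m=(T_{V_k,m})_k$ and $y_m=(y_{j,m})_j$. Then
\[ \sT_m=M_m\,y_m+(\text{a polynomial in }y_1,\dots,y_{m-1}) \]
for an $\ell\times\ell$ matrix $M_m$ depending on $P$.

\begin{lem}\label{jac}
On a hyperplane $P_i+m\eps d_i=n$, with $n\in\ZZ$, the function $\det M_m$ vanishes identically, and $\det M_k$ for $k\ne m$ does not.
\end{lem}
\begin{proof}
By \eqref{block} the $i$th column of $M_k$ is divisible by $1-K^{-\al_i}q_i^{2k}$. So $\det M_k$ is this factor times a Laurent polynomial $G$ in $K$ and $q$ with integer coefficients. At $q=1$ the matrix $M_k$ is the logarithmic Jacobian of the characters of the $V_k$, which generate the invariant ring. Its determinant is then the Weyl denominator. So $G|_{q=1}$ vanishes on no component of $\{K^{\al_i}=1\}$. As $q$ is transcendental, $G$ vanishes on no component of $\{K^{\al_i}=q_i^{2m}\}$.
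\end{proof}

\section{Integrals of screening currents}\label{sec:im}

\subsection{Shuffle products}
Let $\mathcal F_\gamma$ be the space of functions on words of weight $\gamma$, and identify a word with its characteristic function. Define an associative product by
\[ w'*w=\sum_{w''}q^{\frac12\sum\pm(\al_{i'_a}|\al_{i_b})}\,w''. \]
The outer sum is over shuffles. The inner sum is over letters $i'_a$ of $w'$ and $i_b$ of $w$, with sign $+$ when $i'_a$ stands to the left of $i_b$. Put $J_P(x)=\sum_wx(w)J_w(P)$. Call $x$ \emph{$P$-cyclic} if $x(wi)=K^{-\al_i}x(iw)$ for all words $w$ and all $i\in I$. Momenta are always read modulo $\delta$.

\begin{lem}\label{prod}
Let $x'\in\mathcal F_{\gamma'}$ and $x\in\mathcal F_\gamma$, where $\gamma+\gamma'=m\delta+l\al_i$ with $l\geq0$ arbitrary. Put $P'=P+\eps\gamma/2$ and $P''=P-\eps\gamma'/2$, and suppose $x$ is $P''$-cyclic. Then
\[ J_P(x'*x)=\begin{cases}J_{P'}(x')\,J_{P''}(x)&\text{if }(\gamma|P'')=0,\\ 0&\text{if }(\gamma|P'')\in\ZZ_{>0}.\end{cases} \]
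\end{lem}
\begin{proof}
Multiply the integrands of $J_{P'}(x')$ and $J_{P''}(x)$, in variables $\theta'$ and $\theta$, by
\[ \prod_{a,b}\big(1-ze^{\ii(\theta_b-\theta'_a)}\big)^{\eps(\al_{i'_a}|\al_{i_b})} \]
and integrate. The result $F(z)$ is holomorphic for $|z|<1$, and $F(0)=J_{P'}(x')J_{P''}(x)$. For $0<|\theta|<2\pi$ we have $1-e^{-\ii\theta}=|2\sin\frac\theta2|\,e^{\ii(\pm\pi-\theta)/2}$, where $\pm$ is the sign of $\theta$. Hence $F(z)\to J_P(x'*x)$ as $z\uparrow1$, by dominated convergence. The bound on $\eps$ needed here does not depend on $l$: negative exponents occur only between different letters, so the variables with letter $i$ may be integrated out first, one at a time.

Now rotate all the $\theta_b$ around the circle by an angle $\varphi$. By cyclicity the integrand of $J_{P''}(x)$ is multiplied by $e^{\ii\varphi(\gamma|P'')}$. So $F(z)=e^{\ii\varphi(\gamma|P'')}F(ze^{\ii\varphi})$. Thus $F$ is constant in the first case and zero in the second.
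\end{proof}

The function $t_{V,m}^P(w):=\Tr_V(Ke_w)$ on words of weight $m\delta$ is $P$-cyclic. The coproduct $e_i\mapsto e_i\otimes1+k_i\otimes e_i$ gives $t^P_{V\otimes V',m}=\sum_nt^P_{V',n}*t^P_{V,m-n}$. So by Lemma~\ref{prod}, $V\mapsto T_V$ is a ring homomorphism. A shift of $V$ by $a$ replaces $\la$ by $a\la$.

\subsection{Weyl invariance and decay}
Let $\|K\|_k$ be the maximum of $|K^\mu|$ over the weights $\mu$ of $V_k$. Then
\begin{equation}\label{Kprod}
\prod_k\|K\|_k=\prod_{\al\in\Delta_+}e^{\pi|\Im(\al|P)|}.
\end{equation}

\begin{prop}\label{improp}
The vector $T_m(P)$ is $W$-invariant and entire of exponential type. If $p$ is real and regular and $e^{\ii\varphi}\notin\RR$, then along the ray $P=Re^{\ii\varphi}p$, $R\to\infty$,
\[ T_{V_k,m}(P)=O\big(R^{-m(h-1)+1/4}\|K\|_k\big). \]
\end{prop}
\begin{proof}
Expand the trace over weight spaces. Each term assigns a weight $\mu(\theta)$ of $V_k$ to each of the $mh$ arcs into which the $\theta_a$ cut the circle, and its dependence on $P$ is through $\exp\big(-\ii\int_0^{2\pi}(\mu(\theta)|P)d\theta\big)$. So $T_{V_k,m}$ is entire, of exponential type bounded independently of $\eps$.

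On the ray, a unique weight maximizes $(\mu|\Im P)$. At most $m$ arcs carry it, since the letters between two such arcs add up to a positive multiple of $\delta$. So the modulus of the exponential is at most $\|K\|_k\exp(-CR\sum g)$, where $C>0$ and $g$ runs over the lengths of $m(h-1)$ of the arcs. The estimate follows from H\"older's inequality, because the product of sines lies in any prescribed $L^s$, $s<\infty$, once $\eps$ is small.

For invariance, take $P^0$ with $(\al_i|P^0)=0$, and let $K_0$ be its twist. On $V_k$ consider $S=\sum_nb_nz^nf_i^n$, where $b_0=1$ and $[n]_{q_i}b_n=-q_i^{1-n}(q_i-q_i^{-1})b_{n-1}$. This operator is unipotent and commutes with $K_0$ and with all $e_j$, $j\in I\setminus\{i\}$. The usual formula for $[e_i,f_i^n]$ gives $(e_i+zk_i)S=S(e_i+zk_i^{-1})$. Hence $\Tr(K_0e_w)$ takes the same value after either of the substitutions $e_i\mapsto e_i+zk_i^{\pm1}$. The coefficient of $z^l$ in this identity reads
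\[ i^l*t^{P^-}_{V_k,m}=t^{P^+}_{V_k,m}*i^l,\qquad P^\pm:=P^0\pm\tfrac12l\eps\al_i, \]
where $i^l$ is the word with $l$ letters $i$. That word is $P^0$-cyclic, and $J_{i^l}(P^0)>0$. Applying $J_{P^0}$ and Lemma~\ref{prod} gives $T_m(P^-)=T_m(P^+)$. So $T_m(P^0+s\al_i)-T_m(P^0-s\al_i)$ vanishes for $s\in\frac\eps2\ZZ$. By Jensen's formula it vanishes identically when $\eps$ is small.
\end{proof}

\subsection{Resonances}
The next statement is the one that distinguishes the ground state. It says that the Baxter relations remain solvable on half of the hyperplanes where $M_m$ degenerates.

\begin{prop}\label{res}
Let $P$ be a generic point of a hyperplane $P_i+m\eps d_i=n$ with $n\in\ZZ_{>0}$. Then there are numbers $y_{j,k}$ such that $T_k(P)=\sT_k(y)$ for all $k\le m$.
\end{prop}

Let $U^+$ be the subalgebra of $U_q(\g)$ generated by the $e_j$, $j\in I$. Let $U^{\rm im}\subset U^+$ be the commutative subalgebra generated by the $h_{j,n}$, $n\geq1$. We regard functionals on $U^+_\gamma$ as elements of $\mathcal F_\gamma$. Then $x*i=x\circ r_i$, where $r_i$ is Lusztig's skew derivation ${}_ir$ multiplied by a power of $q$ on each weight space.

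We need the following part of the affine PBW theorem \cite{Be1,Be2}; see also \cite[\S38.1, \S40.2]{Lu2} and \cite[\S3]{BN}. The roots $\al+k\delta$, with $\al\in\Delta_+$ and $k\ge0$, are the inversions $\gamma_1,\gamma_2,\dots$ of an infinite reduced word, which may be chosen so that $\gamma_1=\al_i$. Let $E_k$ be the root vector of $\gamma_k$. Let $U_k$ be the span of the PBW monomials not involving $E_1,\dots,E_k$, so that $U_0=U^+$. Then:
\begin{enumerate}[(a)]
\item $U_{k-1}=\bigoplus_{l\ge0}E_k^lU_k$, and $U_1=\ker r_i$;
\item $E_ku-q^{-(\gamma_k|\gamma)}uE_k\in U_k$ for $u\in U_k$ of weight $\gamma$;
\item $(U_k)_{m\delta}=U^{\rm im}_{m\delta}$ for large $k$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{res}]
We claim that a linear relation $\sum_Va_V\sT_{V,m}=0$ among polynomials in $y$ implies $\sum_Va_VT_{V,m}(P)=0$. Put $t=\sum_Va_Vt^P_{V,m}$, a $P$-cyclic functional on $U^+_{m\delta}$. For a polynomial $u$ in the $h_{j,n}$ of weight $m\delta$ we have $\Tr_V(Ku)=u(\del/\del y)\sT_{V,m}|_{y=0}$. So $t$ vanishes on $U^{\rm im}_{m\delta}$.

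Let $u\in U_k$ have weight $m\delta-l\gamma_k$, $l\ge1$. By (b) and cyclicity,
\[ \Big(1-e^{2\pi\ii\left((\gamma_k|P)+l\eps d_{\gamma_k}\right)}\Big)\,t(E_k^lu)=t(E_k^{l-1}u')\quad\text{for some }u'\in U_k . \]
As $P$ is generic and $\eps$ is irrational, the factor on the left vanishes only if $\gamma_k\in\al_i+\ZZ\delta$ and $l=m$. Since $l\gamma_k\le m\delta$, this forces $k=1$. Starting from (c), use downward induction on $k$ and, for each $k$, induction on $l$. We find that $t$ vanishes on $\bigoplus_{l<m}e_i^lU_1=\ker r_i^m$. So $t$ factors through $r_i^m$, that is, $t=x*i^m$ for some $x$.

In Lemma~\ref{prod} we now have $P''=P+m\eps\al_i/2$, so $(\al_i|P'')=n$. Hence $i^m$ is $P''$-cyclic and $(m\al_i|P'')>0$. Therefore $J_P(t)=0$, which is the claim.

By taking tensor products of shifted fundamental modules and interpolating in the shifts, we deduce that every polynomial relation of weighted degree $m$ among the entries of $\sT_1,\dots,\sT_m$ also holds for $T_1(P),\dots,T_m(P)$. By Lemma~\ref{jac}, $y_1,\dots,y_{m-1}$ are polynomials in $\sT_1,\dots,\sT_{m-1}$, and the equations with $k<m$ have a unique solution. If $b$ is a row vector with $bM_m=0$, then $b\,\sT_m$ is a polynomial in $\sT_1,\dots,\sT_{m-1}$. So $b\,T_m(P)=b\,\sT_m(y)$ for all such $b$. This is the condition for the last equation to be solvable for $y_m$.
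\end{proof}

\section{A spectral gap}\label{sec:gap}
Call an eigenvalue \emph{leading} if it is simple and its real part exceeds that of every other eigenvalue. Put $x=e^{t/r}$. Off the lines on which $\Im t/\pi$ is a wall, define $\phi^0(x)\in\tilde\h$ by
\[ \varpi_\bj(\phi^0)=c_j\,e^{(t-\pi\ii k)/H}\qquad\text{for } k\in\kappa_\bj,\ \ |\Im t-\pi k|<\pi d_j . \]
Its real part extends continuously to all $x\in\CC$. Rescaling $v$ in \eqref{oper} amounts to translating $t$ and rescaling $\la$, so we are free to normalize $v$.

\begin{prop}\label{gap}
There are a normalization of $v$ and a real, strictly dominant $p_0\in\dot\h^*$, with $-w_0p_0=p_0$, such that the following hold.
\begin{enumerate}[(i)]
\item For $x\ne0$, the element $f+xv$ is regular semisimple and conjugate to $\phi^0(x)$. Moreover $\Re\beta_\bj(\phi^0)\ge0$, with equality only on the walls of $\bj$.
\item For $k\in\kappa_\bj$ and $x\in e^{\pi\ii k/r}\RR_{\ge0}$, the element $\s(p_0)+xv$ has a leading eigenvalue in $L_\bj$.
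\end{enumerate}
\end{prop}
\begin{proof}
We first construct the eigenvalues and then identify the element that has them.

\emph{Step 1.} The functions $u^0_\bj=\Re\varpi_\bj(\phi^0)$ are subharmonic in $x$, and harmonic off the wall rays of $\bj$. Write $2u_\bi^0-\sum_{\bj\sim\bi}u^0_\bj=|x|^{1/h^\vee}g(\Im t)$. By (W1) and \eqref{mass}, $g$ vanishes at the walls of $\bi$. Suppose $\ell>1$. Between two consecutive walls of $\bi$, the distribution $g''+g/H^2$ is a nonzero negative measure, and the interval has length $2\pi d_i<\pi H$. So $g>0$ there. For $\ell=1$ this is clear. This proves the inequality in (i).

\emph{Step 2.} Let $\Sigma_\bj$ be the part of the wall rays of $\bj$ lying in $|x|\ge1$. Its complement $\Omega_\bj\subset\CC$ is star-shaped. Consider the set of tuples $(u_\bj)$ of continuous subharmonic functions on $\CC$ with all $u_\bj-u_\bj^0$ bounded. For such a tuple, let $u'_\bi$ be the continuous function which is harmonic on $\Omega_\bi$, equals $\frac12\sum_{\bj\sim\bi}u_\bj$ on $\Sigma_\bi$, and has $u'_\bi-u_\bi^0$ bounded. It exists: add a solution of a bounded Dirichlet problem to
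\[ c_i\Re\big(1+(xe^{-\pi\ii k/r})^{r/d_i}\big)^{d_i/H},\qquad k\in\kappa_\bi. \]
It is unique by the maximum principle for bounded functions.

The function $2u'_\bi-\sum_{\bj\sim\bi}u_\bj$ is superharmonic on $\Omega_\bi$, zero on $\Sigma_\bi$, and bounded below by Step 1. So it is nonnegative. This gives the sub-mean value property for $u_\bi'$ at the points of $\Sigma_\bi$, so $u'_\bi$ is subharmonic. Thus $u\mapsto u'$ preserves our set. It is a contraction for the supremum metric weighted by the Perron-Frobenius vector of the diagram of $\tilde\g$, because the Perron-Frobenius eigenvalue is less than $2$. Let $u$ be the fixed point. The nonnegative superharmonic function $2u_\bi-\sum_{\bj\sim\bi}u_\bj$ on $\Omega_\bi$ is unbounded, so
\begin{equation}\label{pos}
2u_\bi-\sum_{\bj\sim\bi}u_\bj>0\ \text{ on }\Omega_\bi,\qquad 2u_\bi-\sum_{\bj\sim\bi}u_\bj=0\ \text{ on }\Sigma_\bi .
\end{equation}

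\emph{Step 3.} Let $\phi_\bj$ be holomorphic on $\Omega_\bj$, with real part $u_\bj$ and with $\phi_\bj(0)$ real. Define $\phi(x)\in\tilde\h$ by $\varpi_\bj(\phi)=\phi_\bj$. The fixed point is unique, so it inherits the symmetries of the classes $\kappa_\bj$. First, $\phi(e^{2\pi\ii/r}x)=\sigma\phi(x)$. So $p_0:=\phi(0)$ lies in $\dot\h^*$, and it is strictly dominant by \eqref{pos}. If $-w_0\ne1$ then $r=1$, and the diagram automorphism $-w_0$ is a symmetry when combined with $x\mapsto\pm x$. So $-w_0p_0=p_0$.

Next let $k$ be a wall of $\bi$. The map $\kappa_\bj\mapsto2k-\kappa_\bj$ is induced by a diagram automorphism fixing $\bi$: it is trivial if $r=1$, equal to $1$ or $\sigma$ if $r=2$, and a permutation of the outer nodes if $r=3$. So $\beta_\bi(\phi)$ takes complex conjugate values at points which are mirror images in the corresponding ray of $\Sigma_\bi$. Its real part vanishes on the ray. By Schwarz reflection it continues across the ray as $-\beta_\bi(\phi)$. It is bounded near the endpoint, since on the double cover it has an isolated singularity with bounded real part.

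Thus $\phi$ continues across every cut, and changes by a product of commuting simple reflections. The $\tilde W$-invariant polynomials of $\phi(x)$ are therefore entire in $x$. The Borel-Carath\'eodory inequality on discs of radius $|x|/2$ gives $d\phi/dx=O(|x|^{1/h^\vee-1})$, so $\phi=O(|x|^{1/h^\vee})$.

Consider the point of the Kostant slice with the same invariants as $\phi(x)$. Its coordinate of height $\nu$ is a polynomial in $x$ of degree at most $(\nu+1)/h^\vee$, and the point is $\sigma$-equivariant. Note that $h<rh^\vee$ when $r>1$. By \S\ref{sec:fold} the point must be $\s(p_0)+xv'$ with $v'\in\CC v$. Since $\phi$ is unbounded, $v'\ne0$, and we normalize $v=v'$.

Every weight of $L_\bj$ other than $\varpi_\bj$ is at most $\varpi_\bj-\beta_\bj$. So (ii) follows from \eqref{pos}. Finally, $\phi-\phi^0$ has bounded real part, so it is $O(\log|x|)$ along rays other than walls. Rescaling and letting $|x|\to\infty$, we see that $f+xv$ has the same invariants as $\phi^0(x)$. The latter is regular off the walls by Step 1, and all the $f+xv$ with $x\neq0$ are conjugate up to scale. This gives (i).
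\end{proof}

\section{Spectral determinants}\label{sec:ode}
We study \eqref{oper} together with some auxiliary connections, namely
\begin{equation}\label{family}
\del_t+A(t),\qquad A(t)=\s(P)+e^{t/r}v+(\la e^{\eps t})^nX_a,\qquad n\eps H<\nu_a .
\end{equation}
The case $(a,n)=(\ell,1)$ is gauge equivalent to \eqref{oper} by $n(P)$. The connection \eqref{family} depends only on the $W$-orbit of $P$. In a $\tilde\g$-module we consider solutions of $\Psi'=-A\Psi$, and in its dual solutions of $\xi'=\xi A$. The pairing $\xi\Psi$ is independent of $t$. The modules we use are $L_\bj$, $\bigwedge^2L_\bi$ and $\bigotimes_{\bj\sim\bi}L_\bj$. Each has a highest weight $\varpi$, of multiplicity one, which dominates all its weights.

\subsection{Solutions at $-\infty$}
Let $\xi^0(P)$ be the coordinate along the highest weight vector, composed with $n(P)^{-1}$. It is a left eigenvector of $\s(P)$ with eigenvalue $\varpi(P)$. Let
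\[ \T=\{P:\Re P_j>-\eta\text{ for all }j\}, \]
where $\eta>0$ is so small that $\Re(\varpi-\mu)(P)>-\eps/2$ on $\T$ for all weights $\mu$ of our modules. For $P\in\T$, Volterra iteration from $-\infty$ gives a unique solution
\[ \xi(t;P)=e^{t\varpi(P)}\big(\xi^0(P)+O(e^{\eps\Re t})\big),\qquad\Re t\to-\infty . \]
It is holomorphic in $P\in\T$ and entire in $t$ and $\la$. In $L_\bj^*$ we call it $\xi_\bj$. It has the expansion $\sum_{k,m\ge0}\xi_{k,m}\la^me^{(\varpi(P)+k/r+m\eps)t}$, where $\xi_{0,0}=\xi^0$ and
\begin{equation}\label{frob}
\xi_{k,m}\big(\varpi(P)+k/r+m\eps-\s(P)\big)=\xi_{k-1,m}\,v+\xi_{k,m-n}\,X_a .
\end{equation}
This continues each coefficient in $\la$ meromorphically to all $P$.

\subsection{Solutions at $+\infty$}
Pass to the coordinate $z=He^{t/H}$ and return to the Kostant slice, using a gauge transformation by a power $z^{\pm\check\rho}$ (times a constant) and one by $\exp(\mathrm{const}\cdot e/z)$. The connection becomes
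\begin{equation}\label{zform}
\del_z+f+v+\sum_b(H/z)^{\nu_b+1}\big(I_b(P)+\delta_{ab}(\la e^{\eps t})^n\big)X_b+\mathrm{const}\cdot z^{-2}e .
\end{equation}
The terms after $f+v$ are integrable at infinity along rays. Let $k\in\kappa_\bj$. By Proposition~\ref{gap}(i), $f+v$ is semisimple and has an eigenvalue $\mu$ in $L_\bj$, with eigenvector $\psi$ say, for which $\Re(\mu z)$ is maximal throughout the closed strip $|\Im t-\pi k|\le\pi d_j$. Volterra iteration along rays gives a solution $\Psi_{\bj,k}$, entire in $(P,\la)$, which in the gauge \eqref{zform} satisfies $e^{\mu z}\Psi_{\bj,k}\to\psi$ in that closed strip. This limit, taken along any one ray of the closed strip, determines the solution.

The connection is invariant under the combination of $\sigma$, $t\mapsto t-2\pi\ii$ and $\la\mapsto\la q^2$. So we may normalize the eigenvectors in such a way that
\begin{equation}\label{rot}
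(\xi_{\sigma\bj}\Psi_{\sigma\bj,k+2})(\la)=e^{2\pi\ii\varpi_\bj(P)}\,(\xi_\bj\Psi_{\bj,k})(\la q^2).
\end{equation}

\begin{lem}\label{nonzero}
For $\la=0$ and $P\in\T$, none of the pairings $\xi_\bj\Psi_{\bj,k}$ vanishes.
\end{lem}
\begin{proof}
Let $G$ be the simply connected group of $\tilde\g$, with Borel subgroups $B_\pm$. Fix $s\in\RR\setminus\ZZ$, and for each $\bj$ let $k\in\kappa_\bj$ be nearest to $s$. The corresponding eigenvectors $\psi$ are highest weight vectors for a common Borel subgroup. The lines $\CC\Psi_{\bj,k}(0)$ are limits of parallel transports of their lines along $\Im t=\pi s$, so they too come from a single point $g_sB_+\in G/B_+$. In the same way the lines $\CC\xi_\bj(0)$ come from a point $B_-g\in B_-\backslash G$. Define $w_s\in\tilde W$ by $gg_s\in B_-w_sB_+$. We must show that $w_s=1$.

When $s$ crosses an integer, precisely the lines of the nodes $\bi$ having a wall there are changed. These nodes are mutually non-adjacent, so we may treat them one at a time. Each moves the flag to a different point of a projective line of type $\bi$. This replaces $w_s$ by $w_s$ or $w_ss_\bi$, and necessarily by the latter if $w_ss_\bi<w_s$. By (W2), $w_{s+2}=w_sw'$, where $w'$ is a product of simple reflections from distinct $\sigma$-orbits. By the symmetry, $w_{s+2}=\sigma w_s\sigma^{-1}$. So $w'\sigma$ is conjugate to $\sigma$.

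Suppose $w'\sigma x=x$ with $x\in\tilde\h$. Then $x-\sigma x$ lies in the span of the coroots occurring in $w'$, and its coefficients sum to zero over each orbit. Hence $x=\sigma x=w'x$. The fixed spaces of $w'\sigma$ and $\sigma$ have equal dimension, so they coincide. Thus $w'$ fixes $\check\rho$, and $w'$ is the empty product. So $w_s$ never changes, and it therefore has no descents.
\end{proof}

By \eqref{rot} and Lemma~\ref{nonzero} we may define the spectral determinants, for $P\in\T$, by
\[ Q_j(\la q^k;P):=\frac{(\xi_\bj\Psi_{\bj,k})(\la)}{(\xi_\bj\Psi_{\bj,k})(0)},\qquad Q_j=\sum_mQ_{j,m}(P)\la^m . \]

\subsection{The $Q\tilde Q$-system}
\begin{prop}\label{qq}
For $P\in\T\cap s_i\T$ we have $Q_j(\la;s_iP)=Q_j(\la;P)$ when $j\ne i$. Writing $\tilde Q_i(\la)=Q_i(\la;s_iP)$ and $\Pi_i(\la)=\prod_{j\ne i}\prod_{l\in N_{ij}}Q_j(\la q^l)$, we also have
\[ e^{\pi\ii P_i}Q_i(\la q_i)\tilde Q_i(\la q_i^{-1})-e^{-\pi\ii P_i}Q_i(\la q_i^{-1})\tilde Q_i(\la q_i)=2\ii\sin(\pi P_i)\,\Pi_i(\la). \]
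\end{prop}
\begin{proof}
The element $n(P)^{-1}n(s_iP)$ is the exponential of a multiple of the $i$th simple root vector of $\tilde\g^\sigma$. So $\xi_\bj$ is unchanged by $s_i$ when $j\ne i$. Also, by uniqueness, $\xi_\bi(t;P)\wedge\xi_\bi(t;s_iP)$ is a multiple, independent of $\la$, of the solution $\xi$ for $\bigwedge^2L_\bi$. Likewise $\bigotimes_{\bj\sim\bi}\xi_\bj$ is the solution $\xi$ for $\bigotimes_{\bj\sim\bi}L_\bj$. These two modules have the same top irreducible summand, of highest weight $2\varpi_\bi-\beta_\bi=\sum_{\bj\sim\bi}\varpi_\bj$, and both solutions factor through it.

Let $k$ be a wall of $\bi$. Along $\Im t=\pi k$, the element $z(f+v)$ has a leading eigenvalue in both modules, by (W1) and Proposition~\ref{gap}(i). Its eigenvector lies in the common summand. So the most rapidly decaying solution is unique up to scale and lies in that summand. Comparing asymptotics,
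\[ \Psi_{\bi,k+d_i}\wedge\Psi_{\bi,k-d_i}=\mathrm{const}\cdot\bigotimes_{\bj\sim\bi}\Psi_{\bj,k_\bj}, \]
with a constant independent of $\la$. Pair this with $\xi$ and use \eqref{rot}, together with $\varpi_\bi(P)-\varpi_\bi(s_iP)=P_i/d_i$. We obtain the stated identity up to a factor independent of $\la$. Setting $\la=0$ fixes the factor.
\end{proof}

Let $\Theta^{a,n}_m(P)$ be the value of the vector $\sT_m$ under the substitution \eqref{baxter} with $c=1$, using the spectral determinants of \eqref{family}.

\begin{lem}\label{entire}
$\Theta^{a,n}_m$ extends from $\T$ to an entire $W$-invariant function. If $p$ is real and strictly dominant, then $\zeta\mapsto\Theta^{a,n}_m(\zeta p)$ has order at most one.
\end{lem}
\begin{proof}
By Proposition~\ref{qq}, the substitution turns $Y_{i,q_i^{-1}}(1+A_{i,1}^{-1})$ into
\[ \frac{K^{\omega_i-\al_i/2}}{\Pi_i(\la q_i)}\cdot\frac{e^{2\pi\ii P_i}Q_i(\la q_i^2)\tilde Q_i(\la q_i^{-2})-e^{-2\pi\ii P_i}Q_i(\la q_i^{-2})\tilde Q_i(\la q_i^2)}{2\ii\sin\pi P_i}, \]
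which is $s_i$-invariant. By \eqref{block}, $\Theta_m^{a,n}$ is $s_i$-invariant on $\T\cap s_i\T$. Since $\T$ is the tube over a convex neighbourhood of the closed dominant chamber, the $W$-invariant extension of $\Theta_m^{a,n}$ from the tube over that chamber is holomorphic everywhere.

For the order, it suffices to show that the coefficients in $\la$ of $\Psi_{\bj,k}(0)$ and of $\xi_\bj(0)$ are meromorphic of order at most one in $\zeta$. Let $R=|\zeta|$ be large and $|\la|\le1$. The perturbation in \eqref{zform} has integral $O(R)$ over $|z|\ge R$, so $|\Psi_{\bj,k}|\le e^{CR}$ at $|z|=R$. From there to $t=0$ there is a path of length $O(\log R)$, along which $A=O(R)$ after conjugation by $R^{-\check\rho}$. Hence $|\Psi_{\bj,k}(0)|\le e^{CR\log R}$.

By \eqref{frob}, the poles of a given coefficient of $\xi_\bj$ have bounded order and lie in finitely many real arithmetic progressions. So every unit interval contains a radius $R$ for which the circle $|\zeta|=R$ stays a fixed distance from these progressions. Conjugate by $n(P)$, so that the operators in \eqref{frob} become triangular. On such a circle their inverses are uniformly bounded, and are $O(1/k)$ for $k\ge CR$. So the coefficient is $O(e^{CR})$ there.
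\end{proof}

\subsection{Large momenta}
\begin{prop}\label{wkb}
There are an angle $\varphi\in(0,\pi/2)$ and a nonempty open set $\mathcal U=-w_0\mathcal U$ of real, strictly dominant weights with the following property. For $p\in\mathcal U$ and $P=Re^{\pm\ii\varphi}p$, the $k$th entry of $\Theta^{a,n}_m(P)$ is
\[ O\big(R^{m(\eps H-\nu_a/n)}\|K\|_k\big),\qquad R\to\infty . \]
\end{prop}
\begin{proof}
By Cauchy's estimates it suffices to bound each $Q_j(\la;P)$, uniformly in $R$, on the disc $|\la|^n\le R^{\nu_a-n\eps H}$.

Put $\zeta=Re^{\pm\ii\varphi}$, where $H\varphi<\pi$. Choose $l\in\kappa_\bj$ and restrict to the line $t=s+\pi\ii l+H\log\zeta$, $s\in\RR$. Choose a smooth coordinate $\tau$ on this line with $\tau=s$ for $s\ll0$ and $\tau=He^{s/H}$ for $s\gg0$. Bring the connection to the Kostant slice in the coordinate $\zeta\tau$. It becomes $\del_\tau+\zeta A_0+B$, where, with $s'=ds/d\tau$,
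\begin{align*}
A_0&=f+\sum_b(s')^{\nu_b+1}I_b(p)X_b+(s')^{h^\vee}e^{(s+\pi\ii l)/r}v,\\
B&=\zeta^{-\nu_a}(s')^{\nu_a+1}(\la e^{\eps t})^nX_a+\mathrm{const}\cdot\zeta^{-1}\{s,\tau\}\,e ,
\end{align*}
and $\{s,\tau\}$ is the Schwarzian derivative. On our disc, $|B|$ is dominated by a bounded integrable function independent of $R$. The matrix $A_0$ tends to limits at $\tau=\pm\infty$ with integrable error, and its derivative is bounded and integrable.

Now $A_0$ is conjugate to $s'\cdot(\s(p)+e^{(s+\pi\ii l)/r}v)$. For $p=p_0$, Proposition~\ref{gap} shows that it has a leading eigenvalue $\mu(\tau)$ in $L_\bj$ for every $\tau\in[-\infty,\infty]$. By compactness the same is true of $e^{\pm\ii\varphi}A_0$, with a uniform gap, when $p$ is near $p_0$ and $\varphi$ is small. This defines $\mathcal U$ and $\varphi$.

Split off the leading eigenline by a bounded change of basis with bounded inverse and with bounded integrable derivative. This replaces $B$ by a matrix $\tilde B$ obeying the same bounds. Up to a factor independent of $\la$, we may then write
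\[ \Psi_{\bj,l}=e^{-\zeta\int_0^\tau\mu}\,(\psi_1,\psi_2),\qquad(\psi_1,\psi_2)\to(1,0)\text{ as }\tau\to+\infty. \]
On the complementary block, the propagator of $\del_\tau+\zeta(A_0-\mu)$ from $\tau'$ back to $\tau<\tau'$ is $O(e^{-CR(\tau'-\tau)})$ for large $R$, with $C>0$. This is the standard bound for slowly varying coefficients \cite{Co}. The Volterra equations now show in turn that $(\psi_1,\psi_2)$ is uniformly bounded, that $\psi_2=O(1/R)$, and that
\[ \psi_1(-\infty)=\exp\int_\RR\tilde B_{11}\,d\tau+O(1/R). \]
So $|\psi_1(-\infty)|$ is bounded above and below. The pairing $\xi_\bj\Psi_{\bj,l}$, evaluated at $\tau=-\infty$, is $\psi_1(-\infty)$ times a factor independent of $\la$. Hence $Q_j$ is bounded.
\end{proof}

\begin{lem}\label{indep}
The vectors $\Theta^{a,m}_m(P)$, $a=1,\dots,\ell$, lie in the image of $M_m$ for all $P\in\T$. They are linearly independent for generic $P$.
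\end{lem}
\begin{proof}
For $n=m$ we have $Q_j=1+Q^{a}_{j,m}\la^m+\cdots$. So $\Theta^{a,m}_m$ is $M_m$ applied to the vector with entries $(q_j^{-m}-q_j^m)Q^a_{j,m}$. By Lemma~\ref{jac} it remains to show that $\det(Q^a_{j,m})\not\equiv0$.

Fix a real, strictly dominant $P$. First-order perturbation theory gives
\[ q^{km}Q^a_{j,m}=\frac1{\xi_\bj\Psi_{\bj,k}}\int_{\RR+\pi\ii k}e^{m\eps t}\,\xi_\bj X_a\Psi_{\bj,k}\,dt , \]
with the solutions taken at $\la=0$. The ratio $\xi_\bj X_a\Psi_{\bj,k}/\xi_\bj\Psi_{\bj,k}$ is $O(e^{-\nu_a\Re t/H})$ at $+\infty$. At $-\infty$ it tends to $\del\varpi_\bj(P)/\del I_a$, the derivative in the direction $X_a$ of the leading eigenvalue of $\s(P)$. So $m\eps\,Q^a_{j,m}\to\del\varpi_\bj(P)/\del I_a$ as $\eps\to0$. The limit is the inverse of the Jacobian matrix of $P\mapsto(I_a(P))$, and is invertible.
\end{proof}

\section{Identification of the two sides}\label{sec:proofs}

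\subsection{A vanishing lemma}
Fix $m\ge1$. Call an entire $W$-invariant function $Z:\dot\h^*\to\CC^\ell$ \emph{admissible of degree $\nu$} if the following hold.
\begin{enumerate}[(i)]
\item At generic points in $\T$ of each hyperplane $P_i+m\eps d_i=n\in\ZZ_{>0}$, the vector $Z(P)$ lies in the image of $M_m$.
\item For $p\in\mathcal U$, the function $Z(\zeta p)$ has order at most one, and its $k$th entry is $O(R^\nu\|K\|_k)$ on the rays $\zeta=Re^{\pm\ii\varphi}$.
\end{enumerate}
By Lemmas~\ref{entire} and~\ref{indep} and Proposition~\ref{wkb}, $\Theta^{a,m}_m$ is admissible of degree $m\eps H-\nu_a$.

\begin{lem}\label{vanish}
An admissible function of degree $1-h+\frac14$ is a constant multiple of $\Theta^{\ell,m}_m$. An admissible function of degree $-h+\frac14$ is zero.
\end{lem}
\begin{proof}
Let $Z_1,\dots,Z_\ell$ be admissible, with degrees summing to $\nu$. Their determinant is entire and $W$-invariant. By (i) and Lemma~\ref{jac} it vanishes on the hyperplanes $(\al|P)+m\eps d_\al\in\ZZ_{>0}$ for simple $\al$, and hence for all $\al\in\Delta$. These hyperplanes are distinct, so
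\[ F(P):=\det(Z_1,\dots,Z_\ell)\prod_{\al\in\Delta}\Gamma\big(1-m\eps d_\al-(\al|P)\big) \]
is entire and $W$-invariant. By Stirling's formula and \eqref{Kprod}, the exponential factors cancel, and
\[ F(\zeta p)=O\big(R^{\nu+|\Delta_+|}\big)\qquad\text{for }\zeta=Re^{\pm\ii\varphi},\ p\in\mathcal U . \]
Since $\mathcal U=-w_0\mathcal U$, the same bound holds on the two opposite rays. The four rays cut the plane into sectors of opening less than $\pi$, and $F(\zeta p)$ has order at most one. By the Phragm\'en-Lindel\"of principle it is a polynomial in $\zeta$ of degree at most $\nu+|\Delta_+|$. As $\mathcal U$ is open, $F$ is constant if $\nu+|\Delta_+|<1$ and zero if $\nu+|\Delta_+|<0$.

Take $Z_a=\Theta^{a,m}_m$, and recall that $\sum_a\nu_a=|\Delta_+|$. We get a constant $F_0$, which is nonzero by Lemma~\ref{indep}. Let $F_a$ be obtained by replacing the $a$th column with the given function $Z$. By Cramer's rule $Z=\sum_a(F_a/F_0)\Theta^{a,m}_m$.

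In the first case of the lemma, the exponent $\nu+|\Delta_+|$ for $F_a$ is at most $\nu_a-(h-1)+\frac12$. So $F_a=0$ for $a<\ell$, and $F_\ell$ is constant. In the second case the exponents are smaller by one, and every $F_a$ vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Both sides define ring homomorphisms compatible with shifts. So it is enough to show that $T_m=c^m\Theta^{\ell,1}_m$ for all $m\geq1$.

For $m=1$, Propositions~\ref{improp} and~\ref{res} show that $T_1$ is admissible of degree $1-h+\frac14$. By Lemma~\ref{vanish}, $T_1=c\,\Theta^{\ell,1}_1$ for a constant $c=c(\eps)$.

Let $m\ge2$, assume the identity in lower orders, and put $Z=T_m-c^m\Theta^{\ell,1}_m$. Consider a generic point in $\T$ of a hyperplane as in (i). There $T_k=\sT_k(y)$ for $k\le m$ and some $y$, by Proposition~\ref{res}. Also $c^k\Theta_k^{\ell,1}=\sT_k(y')$ for some $y'$, by definition. The inductive hypothesis and Lemma~\ref{jac} give $y_k=y'_k$ for $k<m$. So $Z=M_m(y_m-y'_m)$, and (i) holds. By Propositions~\ref{improp} and~\ref{wkb} and Lemma~\ref{entire}, $Z$ is admissible of degree $-m(h-1)+\frac14\le-h+\frac14$. So $Z=0$ by Lemma~\ref{vanish}.

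This proves the identity at each order for small $\eps$ with $q$ transcendental. The modules $V_k$ are defined over $\mathbb Q(q)$. For $P$ with dominant real part, $J_w(P)$ and $\Theta^{\ell,1}_m(P)$ are analytic in $\eps$ on $(0,1/(2r))$; note that $\eps H<h-1$ on this interval. So $c(\eps)$ extends meromorphically, and all the identities persist outside a countable set of $\eps$.

It remains to see that $c(\eps)\not\equiv0$. At $q=1$ each $V_k$ specializes to a module over the loop algebra whose composition factors are evaluation modules at one nonzero point \cite{CP}. At $\eps=0$, \eqref{TV} is the Dyson series of
\[ \Tr_{V_k}\exp2\pi\Big(-\ii P+\sum_{j\ne0}e_j+\la e_0\Big). \]
The invariant of degree $h$ of the element in brackets depends linearly and nontrivially on $\la$, and the other basic invariants are constant. The characters of the $V_k$ are local coordinates at generic points. So $T_1\not\equiv0$ at $\eps=0$, and hence for small $\eps$. \qed

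\subsection{Proof of Theorem~\ref{false}}
The functions $Q'_j$ are defined like the $Q_j$. The subdominant solutions at $+\infty$ exist for all $M>0$ \cite{MRV2}, and they are holomorphic in $(P,\la)$: one runs the Volterra iteration in the coordinate $\int(e^{t/r}+\la e^{\eps't})^{1/h^\vee}dt$. We shall show that $Q_{i,1}$ has a pole along the hyperplane $P_i=-\eps$, while $Q'_{i,1}$ has no pole along $P_i=\pm\eps$.

At $\la=0$ the connections \eqref{oper} and \eqref{old} coincide and do not involve $\eps$. So at $\la=0$ we may replace $\T$ by a tube $\T_0$ independent of $\eps$, on which Lemma~\ref{nonzero} holds. For small $\eps$ both hyperplanes meet $\T_0\cap s_i\T_0$, and we work at their generic points in this set. Poles can then come only from the recursion \eqref{frob}. Since $d_i=1$, the node $\bi$ is fixed by $\sigma$. Write $\varpi=\varpi_\bi$. Apart from $\varpi(P)$, the only eigenvalue of $\s(P)$ in $L_\bi$ whose difference from $\varpi(P)$ depends on $P_i$ alone is $\varpi(s_iP)=\varpi(P)-P_i$. So at first order in $\la$, for either connection, only the equation for $\xi_{0,1}$ can be resonant.

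For \eqref{old} that equation gives
\[ \xi_{0,1}=\xi^0v\,\big(\varpi(P)+\eps'-\s(P)\big)^{-1}. \]
The automorphism $\sigma$ acts on $L_\bi$ and commutes with $\s(P)$. It fixes the vectors of weights $\varpi$ and $\varpi-\beta_\bi$. The covector $\xi^0v$ lies in a nontrivial eigenspace of $\sigma$, on which $\s(P)$ therefore does not have the eigenvalue $\varpi(s_iP)$. So $Q'_{i,1}$ has no pole along $P_i=\pm\eps$.

For \eqref{oper} we have instead
\[ \xi_{0,1}=\xi^0X\,\big(\varpi(P)+\eps-\s(P)\big)^{-1}. \]
Its residue along $P_i=-\eps$ is $b\,\xi^0(s_iP)$. Here $b$ is a nonzero multiple of $\xi^0(P)X\psi$, where $\psi$ is the right eigenvector of $\s(P)$ with eigenvalue $\varpi(s_iP)$. By \eqref{frob}, the residue of the coefficient of $\la$ in $\xi_\bi$ is then $b\,\xi_\bi(t;s_iP)|_{\la=0}$. By Lemma~\ref{nonzero}, $Q_{i,1}$ has a pole provided $b\neq0$.

By continuity it suffices to check that $\xi^0X\psi\ne0$ at a generic point of $P_i=0$. There $\xi^0$ and $\psi$ are the left and right eigenvectors of a Jordan block of size two. The number $\xi^0X\psi$ is nonzero exactly when the direction $X$ in the Kostant slice of $\tilde\g^\sigma$ is transverse to the discriminant. Now $f+X$ is regular semisimple \cite{Ko1}. So every irreducible factor of the discriminant is, up to a scalar, monic in $I_\ell$, and its derivative in $I_\ell$ does not vanish identically on its zero set. This gives the required transversality. \qed

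\end{document}
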